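# Superfluid boundary of the two-dimensional continuum Coulomb gas with soft cores

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low-temperature boundary between the superfluid and normal phases of the two-dimensional Coulomb gas with Gaussian vortex cores of radius $r_c$, without restricting the fugacity $z$. Let $z_*=(\ln T)^2/(16\pi r_c^2)$. For every $\delta>0$ and sufficiently small $T$, we prove that the inverse dielectric constant is at least $1-T^c$, with $c>0$, when $z\le(1-\delta)z_*$, and vanishes when $z\ge(1+\delta)z_*$. We also prove that a superfluid–normal transition occurs at every fugacity. The superfluid phase extends to positive vortex chemical potential, where it is re-entrant.

## I. Introduction

Thin superfluid and superconducting films lose their stiffness when thermally excited vortices unbind. The standard description is the two-dimensional Coulomb gas, whose insulating phase is the superfluid and whose conducting phase is the normal state. At low vortex density the two are separated by the Kosterlitz–Thouless (KT) transition [1]. This paper concerns the phase boundary at high fugacity, where vortex cores overlap.

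Renormalization group equations give different answers in this regime. Kosterlitz's equations give a KT line with a universal jump in the stiffness [1], while those of Minnhagen and Wallin give a first-order line at low temperature [2]. Neither is controlled at large fugacity.

Lidmar and Wallin [3] simulated the gas on a continuum, with Gaussian cores. They found a KT transition at every negative chemical potential studied, and concluded that without a hard core the system turns normal at $\mu=0$. In three dimensions, Gaussian charges have been studied by simulation and in the random phase approximation, both of which indicate condensation at low temperature [4].

Rigorous results cover other regimes. Fröhlich and Spencer proved the existence of the insulating phase on the lattice [5]. Later lattice work located the KT line at small fugacity [6] and treated the dual height functions by correlation inequalities, including in random environments [7]. In the continuum, Dimock and Hurd controlled the insulating phase at small fugacity [8], and Yang proved screening at high temperature [9]. Boursier and Serfaty obtained a multipole expansion for vanishing core size [10]. We know of no published proof of a continuum superfluid phase at arbitrary fugacity, or of its boundary at high fugacity.

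Here we obtain both for the soft-core model of Ref. [3]. A superfluid–normal transition exists at every fugacity, and hence at every $\mu\le0$. At low temperature the boundary lies at $z\simeq z_*$, which corresponds to $\mu>0$. Across a window of vanishing relative width, the stiffness falls from almost its bare value to zero. All results are analytic.

Section II defines the model and Sec. III develops the methods. Section IV states and proves the results, which are discussed in Sec. V.

## II. The Coulomb gas model

Charges $s_i=\pm1$ occupy positions $x_i$ on a torus of side $L$. Put $q=\sum_i s_i\delta_{x_i}$, $\beta=1/T$ and $z=e^{\beta\mu}$. The partition function is

$$
Z=\sum_{N_+=N_-}\frac{z^{N}}{N_+!\,N_-!}\int\prod_{i=1}^N d^2x_i\;e^{-(q,Gq)/2},
\qquad G_k=\frac{2\pi\beta\,e^{-k^2r_c^2/2}}{k^2},\tag{1}
$$

where $N=N_++N_-$ and $G(x)=L^{-2}\sum_{k\ne0}G_ke^{ik\cdot x}$. The energy is nonnegative, so $Z$ is finite for all $z$.

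We choose the unit of length so that $r_c^2=2$ and take $L$ to be an integer. Unit squares are called *cells*. We write

$$
\lambda=\ln\beta,\qquad z_*=\lambda^2/32\pi .
$$

Superfluidity is measured by the inverse dielectric function $1-G_k\langle|q_k|^2\rangle/L^2$ at the smallest wave number, $k_0=2\pi/L$. With $M=\sum_is_i\cos(k_0x_{i,1})$, this equals

$$
\epsilon_L^{-1}=1-\frac\beta\pi e^{-k_0^2}\langle M^2\rangle .\tag{2}
$$

Let $\theta$ be the Gaussian field of covariance $G$, plus an independent constant uniform on $[0,2\pi)$. The constant enforces neutrality. Write $E$ for Gaussian expectations and $\theta(a)=\int\theta a$. The sine-Gordon transformation gives

$$
Z=E\,e^{2z\int\cos\theta},\qquad
\epsilon_L^{-1}=\frac{4\pi}{\beta}e^{k_0^2}\langle\theta(a)^2\rangle,\qquad a(x)=L^{-2}\cos k_0x_1.\tag{3}
$$

Throughout, $0<\delta<1/2$, and $c,C$ are positive constants that may depend on $\delta$. Unless stated otherwise, $\beta$ is large depending on $\delta$, and $L$ is large depending on $\beta$.

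## III. Sine-Gordon methods

We need correlation inequalities, a sharp estimate at short distances, and an expansion that removes the short-distance fluctuations.

### A. Correlation inequalities

Let $\phi$ be a centered Gaussian field plus a uniform constant. Let $u$ be a finite signed measure on charge distributions $\sigma$ of integer total charge. Define $\langle\cdot\rangle_u$ by the weight $\exp\int u(d\sigma)\cos\phi(\sigma)$, and let $X$ be a linear functional of the Gaussian variables.

**Lemma 1.** *Let $u\ge0$.*

(a) *If $|u'|\le u$, then $\langle X^2\rangle_u\le\langle X^2\rangle_{u'}$ and $\langle\cos\phi(\sigma)\rangle_u\ge\langle\cos\phi(\sigma)\rangle_{u'}$.*

(b) *Lowering the variances of the independent Gaussian modes, possibly to zero, does not increase $\langle X^2\rangle_u$.*

(c) *$e^{\langle X^2\rangle_u/2}\le\langle e^X\rangle_u\le e^{EX^2/2}$.*

(d) *If $u'$ is signed and $\omega$ is a Poisson counting measure of intensity $e|u'|$, then $\langle X^2\rangle_{u+u'}\ge\mathbf E_\omega\langle X^2\rangle_{u+\omega}$.*

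Parts (a), (b) and the upper bound in (c) go back to Ginibre and to Fröhlich and Park [11]. The lower bound in (c) is the analogue of an inequality of Regev and Stephens-Davidowitz [12].

*Proof.* Write two independent copies as $\phi=\alpha-\alpha'$ and $\phi'=\alpha+\alpha'$. Here $\alpha,\alpha'$ are independent, each with half the covariance and its own uniform constant. Then

$$
u\cos\phi+u'\cos\phi'=(u+u')\cos\alpha\cos\alpha'+(u-u')\sin\alpha\sin\alpha'.
$$

Also $X(\phi')^2-X(\phi)^2=4X(\alpha)X(\alpha')$ and $\cos\phi-\cos\phi'=2\sin\alpha\sin\alpha'$. Expanding the exponential writes each difference in (a) as a positive combination of terms $E[F(\alpha)F(\alpha')]=(EF)^2$.

For a mode $\xi$, the factor $e^{-t\xi(\phi)^2}=e^{-t\xi(\alpha)^2}e^{-t\xi(\alpha')^2}e^{2t\xi(\alpha)\xi(\alpha')}$ has the same type of expansion. This gives (b), with limits justified because the cosine weight is bounded above and below.

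That weight is a positive superposition of terms $e^{i\phi(\rho)}$, and $|Ee^{X+i\phi(\rho)}|=e^{EX^2/2}Ee^{i\phi(\rho)}$. This gives the upper bound in (c). For the lower bound, take $u'=u$. The form $\langle F(\alpha)F'(\alpha')\rangle$ is positive semidefinite, and Cauchy–Schwarz with $F=e^X$, $F'=1$ gives $\langle e^{X/2}\rangle^4\le\langle e^X\rangle$. Iterating proves the claim.

For (d), note that $e^{\cos t}$ has positive Fourier coefficients, and that of $\cos t$ exceeds one. By (a), replacing $u'\cos\phi$ by $|u'|e^{\cos\phi}$ lowers $\langle X^2\rangle$. The new weight is proportional to

$$
\mathbf E_\omega\exp\Big[\int u\cos\phi+\sum_{\sigma\in\omega}(\cos\phi(\sigma)-1)\Big].
$$

The Gaussian expectation of this exponential decreases with $\omega$, and so does $\langle X^2\rangle_{u+\omega}$. The Harris inequality, which says that decreasing functions of a Poisson process are positively correlated, gives (d). ∎

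In particular, **$\epsilon_L^{-1}$ is nonincreasing in $z$, and $\beta\epsilon_L^{-1}$ is nondecreasing in $\beta$.**

Let $Q$ be a nonnegative quadratic form whose eigenvalues relative to the covariance are at most $1/4$. Linearizing $e^Q$ by a Gaussian integral and using (c) gives

$$
\langle e^Q\rangle_u\le Ee^Q\le e^{2EQ}.\tag{4}
$$

### B. The short-distance estimate

Let $\psi$ be the Gaussian field with covariance $G^s_k=2\pi\beta(e^{-k^2}-e^{-2k^2})/k^2$, including $k=0$. In real space, $G^s$ is the periodization of

$$
\frac\beta2\int_1^2e^{-x^2/4t}\,\frac{dt}t .\tag{5}
$$

For a cell $b$, put $Y_b=|\int_be^{i\psi}|$.

**Lemma 2.** *If $z\le(1-\delta)z_*$, then for every set $A$ of cells,*

$$
E\,e^{2z\sum_{b\in A}Y_b}\le e^{|A|},\qquad
E\prod_{b\in A}(e^{2zY_b}-1)\le\beta^{-c|A|}.\tag{6}
$$

*Proof.* **Only flat regions contribute.** Put $\eta=\delta/20$, $\Lambda=\beta^\eta$ and $\Omega=\{|\partial_1\psi|\le2\Lambda\}$. Cut a horizontal unit segment into $\lceil\beta^{\eta/2}\rceil$ intervals $I$ of length $h$. Fix an integer $m\ge4/\eta$, so that $h^m\le\beta^{-2}$.

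On $I$, the Taylor polynomial $\Pi$ of degree $m$ approximates $\psi$ and its first derivative to within $e_I=h^{m-1}\int_I|\partial_1^{m+1}\psi|$. If $e_I\le1$, then $\{|\Pi'|\le\Lambda\}\subset\Omega$. The rest of $I$ consists of $O(m)$ intervals on which $\Pi'$ is monotone. Integration by parts bounds $|\int e^{i\Pi}|$ on each by $4/\Lambda$. Therefore

$$
\Big|\int_Ie^{i\psi}\Big|\le|\Omega\cap I|+C/\Lambda+he_I,
$$

which is also trivially true if $e_I>1$. Summing over $I$ and integrating vertically gives

$$
Y_b\le|\Omega\cap b|+C\beta^{-\eta/2}+\beta^{-2}\int_b(\partial_1^{m+1}\psi)^2.\tag{7}
$$

**The cost of flatness.** Take any translate of the square grid with $\nu=\lceil\sqrt\lambda\rceil^2$ points per cell. Let $\mathcal K$ be the covariance matrix of $\partial_1\psi$ on this grid. For a set $A'$ of grid points,

$$
P(A'\subset\Omega)\le e^{2|A'|}E\,e^{-\sum_{A'}(\partial_1\psi)^2/2\Lambda^2}
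=e^{2|A'|}\det(1+\mathcal K_{A'}/\Lambda^2)^{-1/2}.
$$

By Jensen's inequality in the eigenbasis of $\mathcal K_{A'}$, the logarithm of the determinant is at least the trace of $\ln(1+\mathcal K/\Lambda^2)$ over $A'$. The symbol of $\mathcal K$ is at least $k_1^2G^s_k$, and the Brillouin zone contains $\{k^2\le\lambda\}$. As $L\to\infty$, the trace per point is therefore at least

$$
\frac1\nu\int_{k^2\le\lambda}\frac{d^2k}{(2\pi)^2}\ln(1+\beta^{-2\eta}k_1^2G^s_k)
\ge\frac1\nu\Big[\frac{(1-2\eta)^2\lambda^2}{8\pi}-C\lambda\Big].
$$

Since $z_*/\nu$ is of order $\lambda$, we obtain $P(A'\subset\Omega)\le e^{-2(1-\delta/4)z_*|A'|/\nu}$.

The area $|\Omega\cap A|$ is the average, over grid translations, of $1/\nu$ times the number of grid points in $\Omega\cap A$. Put $z_1=(1-\delta/2)z_*$. Jensen's inequality and a sum over $A'$ give

$$
E\,e^{2z_1|\Omega\cap A|}\le(1+e^{-\delta z_*/2\nu})^{\nu|A|}=e^{o(1)|A|}.
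$$

Now use (7) and Hölder's inequality with exponent $p=(1-\delta/2)/(1-\delta)$. By (4), the last term of (7) contributes $e^{o(1)|A|}$. This proves the first bound in (6).

**Occupied cells.** Use $e^x-1\le e^x\min(x,1)$, Hölder's inequality, and the first bound with $\delta/2$. The conjugate exponent $p'$ is at least two. For any $A''\subset A$, the second expectation in (6) is thus at most $e^{|A|}[E\prod_{b\in A''}(2zY_b)^2]^{1/p'}$.

Choose $|A''|\ge c|A|$ with the cells of $A''$ separated by a large constant. Then

$$
E\prod_{b\in A''}Y_b^2=\int\prod_b d^2x_b\,d^2y_b\,e^{-(q,G^sq)/2},\qquad q=\sum_b(\delta_{x_b}-\delta_{y_b}),
$$

with $x_b,y_b\in b$. By (5), the self-energy of a dipole is at least $c\beta|x_b-y_b|^2$. Two dipoles at distance $d$ interact by at most $C\beta e^{-cd^2}|x_b-y_b||x_{b'}-y_{b'}|$. The self-energies dominate, so the integral is at most $(C/\beta)^{|A''|}$. Since $z\le\lambda^2$, the second bound follows. ∎

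### C. Reduction to a dilute perturbation

From now on, $\phi$ is the unsmeared field, with covariance $G^0_k=2\pi\beta/k^2$ and a uniform constant.

**Lemma 3.** *Let $z\le(1-\delta)z_*$. There are $c_1>0$ and a finite signed measure $u$ with the following properties, where $\ell_0=\beta^{c_1}$.*

*Each $\sigma$ is a bounded density of integer charge. It is supported in a compact connected set $K_\sigma$ that has nonempty interior and can be covered by $m_\sigma$ discs of radius $\ell_0$. For every disc $B$ of radius $\ell_0$,*

$$
\int_{K_\sigma\cap B\ne\emptyset}\ell_0^{6m_\sigma}\,|u|(d\sigma)\le1.\tag{8}
$$

*Moreover,*

$$
(1-\epsilon_L^{-1})^{1/2}\le2\Big(1-\frac{4\pi}\beta\langle\phi(a)^2\rangle_u\Big)^{1/2}+\beta^{-1}.\tag{9}
$$

*Proof.* **Truncating the cores.** Let $g(x)=e^{-x^2/4}/4\pi$. If cell $b$ contains $n_b$ particles, put $r_b=\lambda\sqrt{n_b}$. Let $g_b$ be $g$ restricted to $|x|\le r_b$ and normalized. Smear each particle in $b$ with $g_b$, and call the resulting charge density $\tilde q$. For neutral configurations,

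$$
(q,Gq)=(\tilde q,G^0\tilde q)+\sum_{i,j}s_is_j\big[G^s(x_i-x_j)+e_{ij}\big].\tag{10}
$$

For particles in cells $b,b'$, the term $e_{ij}$ is the periodization of $\beta(U_b*g+U_{b'}*g_b)$ at $x_i-x_j$. Here $U_b$ is the logarithmic potential of $g-g_b$. The zero Fourier modes cancel by neutrality, since that of $e_{ij}$ is a function of $b$ plus a function of $b'$.

By Gauss's law, $|\nabla U_b(x)|\le Ce^{-\max(|x|,r_b)^2/4}$. If $d$ is the distance between the cell centers, it follows that

$$
|e_{ij}|\le C\beta(e^{-cr_b^2}+e^{-cr_{b'}^2})e^{-cd^2},\qquad\sum_{i,j}|e_{ij}|\le N/\beta.\tag{11}
$$

Represent the first term of (10) by $\phi$. Then $Z=E\,\Xi(\phi)$, where $\Xi$ is a sum over all configurations, neutral or not, containing the factor $e^{i\phi(\tilde q)}$.

**Polymers.** Call two occupied cells *linked* if $d\le r_b+r_{b'}$. Each configuration splits uniquely into linked components $\gamma$, called polymers. Thus $\Xi$ is the partition function of a polymer gas with pair interaction $v$.

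If two polymers have linked cells, then $v=+\infty$. Otherwise $v$ consists of the cross terms in the last sum of (10), and (5) and (11) give

$$
|v(\gamma,\gamma')|\le\beta^{-1}\sum_{b\in\gamma,\,b'\in\gamma'}e^{-cd^2}.
$$

We use the tree bound of Procacci and Yuhjtman, in Ueltschi's form [13]. If $\sum_{i<j\in I}v_{ij}\ge-\sum_{i\in I}B_i$ for all subsets $I$, with $B_i\ge0$, then

$$
\Big|\sum_{\text{connected graphs}}\prod_{ij}(e^{-v_{ij}}-1)\Big|
\le e^{\sum_iB_i}\sum_{\text{trees}}\prod_{ij}(1-e^{-|v_{ij}|}).
$$

Infinite values follow by a limit. In our case $B_i=CN(\gamma_i)/\beta$ is admissible.

The Mayer series for $\ln\Xi$ has the form $\int u(d\sigma)\cos\phi(\sigma)$, where $\sigma$ is the total smeared charge of a cluster. The sine terms cancel by charge conjugation. We now prove absolute convergence together with (8).

**Summing the clusters.** Choose $\eta>0$ with $e^{5\eta}(1-\delta)\le1-\delta/2$. With interaction $G^s$, the configurations occupying exactly the cells of $A$ have total weight $E\prod_{b\in A}(e^{2z\int_b\cos\psi}-1)$. Apply Lemma 2 at fugacity $ze^{5\eta}$. The configurations with prescribed occupation numbers then have weight at most $\prod_b\beta^{-c_0}e^{-5\eta n_b}$, for some $c_0>0$. The terms $e_{ij}$ and $B_i$ cost at most $e^{\eta N}$.

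Choose also a spanning tree of links inside each polymer. The Mayer series is then bounded by a sum over trees whose vertices are pairs $(b,n)$. Edges are of two kinds, internal to a polymer or between polymers. Vertices have weight $\beta^{-c_0}e^{-4\eta n}$, and edges have weight at most $\mathbf 1_{\rm linked}+e^{-cd^2}$.

Each tree defines a connected set containing the support of $\sigma$. It consists of the discs of radius $r_b+1$ about the vertices and the segments along the edges. Let $K_\sigma$ be such a set with the smallest covering number. For every tree of the cluster,

$$
m_\sigma\le C\sum_{\rm vertices}(1+\lambda^2n/\ell_0^2)+C\sum_{\rm unlinked\ edges}d/\ell_0 .
$$

For small $c_1$, inserting $(2\ell_0^6)^{m_\sigma}$ therefore costs at most $\beta^{c_0/2}e^{\eta n}$ per vertex and $e^d$ per unlinked edge. The new vertex weight is $w(n)=\beta^{-c_0/2}e^{-3\eta n}$. The new edge weights, summed over $b'$ and both kinds, are at most $C\lambda^2(n+n')$. Furthermore,

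$$
\sum_{n'\ge1}C\lambda^2(n+n')\,w(n')\,e^{\eta n'}\le\eta n.
$$

Induction on the depth of the tree now bounds the sum over all descendants of a vertex $(b,n)$ by $e^{\eta n}$. Trees with a vertex in a given cell thus have total weight at most $C\beta^{-c_0/2}$.

If $K_\sigma$ meets $B$, its cells lie within distance $C\ell_0m_\sigma$ of $B$. The left side of (8) is therefore at most $C\ell_0^2\beta^{-c_0/2}\sum_mm^22^{-m}$, which is below one for small $c_1$.

**The observable.** Put $\tilde M=\int\tilde q\cos k_0x_1$. As in (2) and (3),

$$
\frac{4\pi}\beta\langle\phi(a)^2\rangle_u=1-\frac\beta\pi\langle\tilde M^2\rangle .
$$

The densities $g$ and $g_b$ are radial and have equal mass, so $|\tilde M-e^{-k_0^2}M|\le Ck_0^2e^{-\lambda^2/5}N$. Finally, $\langle N\rangle\le2zL^2$ and $\langle N(N-1)\rangle\le(2zL^2)^2$ by (3). The triangle inequality gives (9). ∎

## IV. Results

**Theorem.** *For every $\delta\in(0,1/2)$ there are $T_0,c>0$ such that, for $T<T_0$:*

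(i) *if $z\le(1-\delta)z_*$, then $\liminf_{L\to\infty}\epsilon_L^{-1}\ge1-T^c$;*

(ii) *if $z\ge(1+\delta)z_*$, then $\lim_{L\to\infty}\epsilon_L^{-1}=0$.*

*In addition:*

(iii) *for every $z>0$, $\lim_{L\to\infty}\epsilon_L^{-1}=0$ at all sufficiently high temperatures.*

### A. The superfluid phase

By Lemma 1(d), we may replace the measure $u$ of Lemma 3 by a Poisson family $\omega_0$ of factors $e^{\cos\phi(\sigma)}$, which we call *pins*. We remove the pins scale by scale. The use of localized spin waves follows Fröhlich and Spencer [5], and the decomposition into isolated islands follows Ref. [14]. Lemma 1 replaces the expansion of Ref. [5].

Put $\ell_{j+1}=\ell_j^{3/2}$. At stage $j$ we have pins $\omega_j$ and a closed subspace $\mathcal H_j$ of the Sobolev space $H^1$, containing the constants. The field has Gaussian weight $\exp(-\int|\nabla\phi|^2/4\pi\beta)$ on $\mathcal H_j$. Initially $\mathcal H_0=H^1$.

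Let $S_j=\langle\phi(a)^2\rangle^{1/2}$ in this state, and let $D_j$ be the union of the sets $K_\sigma$ of its pins. Lemma 1(d) and Jensen's inequality give $\langle\phi(a)^2\rangle_u^{1/2}\ge\mathbf ES_0$.

**Islands.** Write $\ell=\ell_j$, $\ell'=\ell_{j+1}$ and $\rho=\ell^{5/4}$, and suppose $\ell'\le L/10$. Call $x\in D_j$ *isolated* if no point of $D_j$ has distance from $x$ in $(10\ell,\ell']$. Its *island* is the part of $D_j$ within distance $10\ell$.

Two islands either coincide or have centers more than $\ell'$ apart. Choose one center $x_I$ for each island $I$. Since $K_\sigma$ is connected, a pin that meets an island lies inside it. Define $\mathcal H_{j+1}$ as the set of functions in $\mathcal H_j$ that are constant on every disc $B(x_I,\rho)$.

To construct functions in these subspaces, let $\Psi_j$ be the map that collapses each $B(x_I,2\rho)$ to its center. It is the identity outside the discs $B(x_I,\ell'/2)$ and is linear in the radius in between. It moves points by at most $2\rho$ and has Lipschitz constant at most $1+C\ell^{-1/4}$.

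Set $\Phi_0=\mathrm{id}$ and $\Phi_{j+1}=\Psi_j\circ\Phi_j$. By induction:

- $\Phi_j$ moves points by at most $3\ell_j^{5/6}\le\ell_j$;
- its Lipschitz constant is at most $1+C\ell_0^{-1/4}$;
- it is constant on all earlier discs, so $f\circ\Phi_j\in\mathcal H_j$ for every Lipschitz function $f$.

**Spin waves.** Let $f_I$ equal one within distance $11\ell$ of $x_I$, vanish beyond distance $\rho/2$, and interpolate logarithmically. Put $h_I=f_I\circ\Phi_j$. This function equals one on the island and vanishes outside $B(x_I,\rho)$.

In the Dirichlet inner product, the $h_I$ are orthogonal to one another and to $\mathcal H_{j+1}$. Their amplitudes $\xi_I$ have Gaussian variances $t_I=2\pi\beta/\int|\nabla h_I|^2$ satisfying

$$
c\beta\ln\ell\le t_I\le\beta\ln\ell .
$$

The lower bound follows from $|\nabla h_I(x)|\le C/(|x-x_I|\ln\ell)$ on the annulus $10\ell\le|x-x_I|\le\rho$. The upper bound follows from the capacity of that annulus.

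By Lemma 1(b), restricting the field to $\phi'+\sum_I\xi_Ih_I$, with $\phi'\in\mathcal H_{j+1}$, lowers $S_j$. There are at most $CL^2/\ell'^2$ islands, and $|\int h_Ia|\le\pi\rho^2/L^2$. By Lemma 1(c), the contribution of the spin waves to $\phi(a)$ therefore has mean square at most $C\beta\ell^{-1}\ln\ell$.

The pins in $I$ give a positive, even, $2\pi$-periodic function of $\phi'_I+\xi_I$, where $\phi'_I$ is the value of $\phi'$ on the disc. Its Fourier coefficients are bounded in modulus by the zeroth one. Integration over $\xi_I$ multiplies the $n$th coefficient by $e^{-t_In^2/2}$. Expanding the logarithm, the result is a constant times

$$
\exp\sum_{n\ge1}a_{I,n}\cos n\phi'_I,\qquad\sum_n|a_{I,n}|\le Ce^{-t_I/2}.
$$

Represent $\phi'_I$ as the average of $\phi'$ over one of the sets $K_\sigma\subset I$, and apply Lemma 1(d) again. The old pins in each island are replaced by new Poisson pins supported in that set. Given the past, each island receives new pins independently, with probability at most $\ell^{-8}$. Together with the pins outside the islands, these form $\omega_{j+1}$. The triangle inequality gives

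$$
S_j\ge\mathbf E[S_{j+1}\mid\text{past}]-C\sqrt\beta\,\ell_j^{-1/3}.\tag{12}
$$

**Disappearance of the pins.** We claim that, for points $y_1,\dots,y_m$ at mutual distances at least $5\ell_j$,

$$
\mathbf P\big(D_j\text{ meets every }B(y_i,\ell_j)\big)\le\ell_j^{-5m}.\tag{13}
$$

For $j=0$, a pin meets at most $m_\sigma$ of these discs. Markov's inequality, the exponential moment formula for a Poisson process, and (8) bound the probability by $\ell_0^{-6m}e^{em}\le\ell_0^{-5m}$.

Suppose $D_{j+1}$ meets $B(y_i,\ell')$. There are two possibilities.

1. One of at most $C$ nearby islands received new pins. This has conditional probability at most $C\ell^{-8}$.
2. The disc contains a nonisolated point of $D_j$. Then $D_j$ meets two discs of radius $\ell$ whose centers belong to a fixed $\ell$-net, lie within $2\ell'+\ell$ of $y_i$, and are at least $8\ell$ apart. There are at most $C\ell^2$ choices of this pair.

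For different $i$, the islands are distinct and the net points are at least $5\ell$ apart. The induction hypothesis bounds the total probability by $(C\ell^{-8}+C\ell^2\ell^{-10})^m\le\ell'^{-5m}$. This proves (13).

Stop at the largest $J$ with $\ell_J\le L/10$. Then $\mathbf P(D_J\ne\emptyset)\le C(L/\ell_J)^2\ell_J^{-5}\to0$ as $L\to\infty$.

If $D_J$ is empty, the field is Gaussian. Take $h(x)=\cos(k_0\Phi_J(x)_1)$, which belongs to $\mathcal H_J$. Since $\Phi_J$ moves points by $o(L)$,

$$
S_J^2\ge\frac{2\pi\beta(\int ha)^2}{\int|\nabla h|^2}\ge\frac\beta{4\pi}\big(1-C\ell_0^{-1/4}-o(1)\big).
$$

Summing (12) and using (9) proves (i). ∎

### B. The normal phase

By monotonicity, it suffices to prove (ii) at $z=(1+\delta)z_*$. Put $z'=(1+\delta/2)z_*$.

**The field lies near the maxima of the cosine.** The pressure $p(z)=L^{-2}\ln Z$ is convex, with $p'(z)=2\langle\cos\theta\rangle_z$. The inequality $\cos\theta\ge1-\theta^2/2$ gives

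$$
\liminf_{L\to\infty}p(z')\ge2z'-\frac12\int\frac{d^2k}{(2\pi)^2}\ln(1+2z'G_k)=2z'-2z_*(1+o(1)).\tag{14}
$$

The last step uses $\frac1{8\pi}\int_0^\lambda(\lambda-t)\,dt=2z_*$.

Replacing $G$ by $G^s$ and dropping neutrality increases $Z$. Lemma 2 therefore gives $p((1-\delta')z_*)\le1$ for any fixed small $\delta'$. Compare $p'(z')$ with the secant between these two fugacities, and let $\delta'\to0$. This shows that $\kappa=\langle1-\cos\theta\rangle_{z'}$ satisfies $\limsup_L\kappa\to0$ as $\beta\to\infty$.

Let $\Gamma$ be any region and put $\Delta=2(z-z')$. Write $\langle\cdot\rangle_\Gamma$ for the state with fugacity $z'$ inside $\Gamma$ and $z$ outside. Jensen's inequality and Lemma 1(a) give

$$
\big\langle e^{\Delta\int_\Gamma(1-\cos\theta)}\big\rangle_z
=\big\langle e^{-\Delta\int_\Gamma(1-\cos\theta)}\big\rangle_\Gamma^{-1}
\le e^{\Delta\kappa|\Gamma|}.\tag{15}
$$

There is no boundary term, so this applies to very small squares. Divide the cells into *tiles* of side $s=1/\lceil12\lambda^{3/4}\rceil$. Call a tile *bad* if the mean of $1-\cos\theta$ on it is at least $10^{-4}$. By (15), any $m$ prescribed tiles are all bad with probability at most $e^{-cm\sqrt\lambda}$.

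**Excluding thin domain walls.** Put $n=\lceil\lambda\rceil$. Consider the fields $\partial_i\theta$ and $n^{-n/2}\partial_j^n\partial_i\theta$, for $i,j\in\{1,2\}$. These fields and their first two derivatives have Gaussian variances and spectral densities at most $C\beta$.

Let $W_b$ be the sum of the squared suprema of these fields on cell $b$. Sobolev's inequality and (4) give, for every set $A$ of cells,

$$
\Big\langle\exp\Big(\frac c\beta\sum_{b\in A}W_b\Big)\Big\rangle\le e^{|A|}.\tag{16}
$$

Group the cells into a grid of rectangular *blocks* with sides between $\lambda^2$ and $2\lambda^2$. A block is *good* if it and its eight neighbors contain no bad tile and no cell with $W_b>\beta^2$.

Any family of blocks contains at least $1/25$ of its members with disjoint neighborhoods. Each neighborhood contains only polynomially many tiles in $\lambda$. A union bound using (15) and (16) therefore gives

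$$
P(m\text{ prescribed blocks are all not good})\le p_0^m,\tag{17}
$$

where $p_0\to0$ as $\beta\to\infty$.

We claim that $|\partial_i\theta|<1/(4s)$ on a good block. Suppose that $F=\partial_i\theta$ violates this somewhere, and put $r=\lambda^{1/4}$. Whenever $|F|$ is more than twice as large at a point within sup-distance $2r$, move to that point. Since $|F|\le\beta$, there are at most $\log_2\beta$ moves, and we stay within the neighboring blocks. We reach a point $y$ with $f=|F(y)|\ge1/(4s)$ and $|F|\le2f$ within distance $2r$.

Consider a horizontal or vertical segment of half-length $r$ centered within distance $r$ of $y$. On it, the Taylor polynomial of $F$ of degree $n-1$ has error at most

$$
\beta n^{n/2}r^n/n!\le1 .
$$

The polynomial is thus bounded by $3f$. Bernstein's inequality bounds its derivative at the center by $3f(n-1)/r\le3f\lambda^{3/4}$. Hence $|F-F(y)|\le f/2$ on the tile containing $y$.

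On each segment crossing that tile in direction $i$, the field $\theta$ is monotone, has slope between $f/2$ and $3f/2$ in modulus, and changes by at least $1/8$. The mean of $1-\cos\theta$ is therefore at least $\frac13(1-16\sin\frac1{16})>10^{-4}$. The tile is bad, which is a contradiction.

It follows that $\theta$ varies by at most $1/2$ on each tile of a good block. Since these tiles are not bad,

$$
\operatorname{dist}(\theta,2\pi\mathbb Z)<1\quad\text{on every good block}.\tag{18}
$$

**High temperature.** For (iii), fix $z$, put $z'=z/2$ and let $\beta\to0$. The integral in (14) tends to zero and $p(0)=0$, so again $\kappa\to0$.

Now use blocks with sides between $s$ and $2s$, where $s$ is a large fixed integer. Call a block good if its mean of $1-\cos\theta$ is below $10^{-4}$ and $|\partial_i\theta|\le1/(8s)$ throughout. Then (18) holds. Equations (15) and (16), the latter for first derivatives only, give (17) with arbitrarily small $p_0$ if we take $s$ large and then $\beta$ small. The remaining argument is common to (ii) and (iii).

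**Vanishing of the stiffness.** Fix $\beta$ and $z$, and allow constants to depend on them. Let $\mathcal C$ range over the clusters of blocks that are not good, counting diagonal neighbors as adjacent. With probability tending to one as $L\to\infty$,

$$
\max_{\mathcal C}|\mathcal C|\le\ln^2L,\qquad\sum_{\mathcal C}|\mathcal C|^4\le2L^2,\qquad\int|\nabla\theta|^2\le CL^2.\tag{19}
$$

The first bound follows from (17) by counting connected sets, and the third follows from (16).

For the second, put $\tau=(\ln L)^{-6}$. On the event that the first bound holds, $e^{\tau|\mathcal C|^4}\le1+\tau|\mathcal C|^4e^{|\mathcal C|}$. Expand the product over clusters and apply (17) to disjoint connected sets. For small $p_0$, the expectation of $e^{\tau\sum|\mathcal C|^4}$ on this event is at most $e^{\tau L^2}$. Markov's inequality gives the claim.

Assume (19). Fill in the regions enclosed by clusters, and call the maximal filled clusters *holes*. Each hole is surrounded by a circuit of good blocks, so the complement of the holes is connected. By (18) and continuity, a single integer $n_0$ satisfies $|\theta-2\pi n_0|<1$ on the whole complement.

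The hole $\bar{\mathcal C}$ of a cluster $\mathcal C$ has width at most $C|\mathcal C|$ and area at most $C|\mathcal C|^2$. Integrating horizontally from its boundary gives

$$
\int_{\bar{\mathcal C}}|\theta-2\pi n_0|\le\operatorname{area}(\bar{\mathcal C})+C|\mathcal C|^2\Big(\int_{\bar{\mathcal C}}|\nabla\theta|^2\Big)^{1/2}.
$$

By Cauchy–Schwarz and (19), $\int|\theta-2\pi n_0|\le KL^2$ for a constant $K$ independent of $L$. Since $\int a=0$, we conclude that $P(|\theta(a)|>K)\to0$.

Finally, apply both bounds of Lemma 1(c). For any fixed $t>0$,

$$
e^{t^2\langle\theta(a)^2\rangle/2}\le\langle e^{t\theta(a)}\rangle
\le e^{tK}+P(|\theta(a)|>K)^{1/2}e^{\beta t^2/4\pi}.
$$

Thus $\limsup_L\langle\theta(a)^2\rangle\le2K/t$. Letting $t\to\infty$ and using (3) proves (ii) and (iii). ∎

## V. Discussion

Define $T_c(z)$ as the supremum of the temperatures at which $\liminf_L\epsilon_L^{-1}>0$. By monotonicity, the gas is superfluid at every $T<T_c(z)$, and $T_c$ is nonincreasing in $z$. Restoring the core radius, the theorem gives

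$$
0<T_c(z)<\infty\quad\text{for all }z>0,\qquad
\ln\frac1{T_c(z)}=(4\sqrt\pi+o(1))\,r_c\sqrt z\quad\text{as }z\to\infty .
$$

In terms of the chemical potential, the low-temperature boundary is

$$
\mu_c(T)=T\Big[\ln\frac{(\ln T)^2}{16\pi r_c^2}+o(1)\Big].
$$

For every $\mu\le0$, the gas is superfluid at low temperature and normal at high temperature. This establishes the existence of the transition observed in Ref. [3]. However, $\mu=0$ is not the edge of the superfluid phase. For every sufficiently small $\mu>0$, the gas is normal at high temperature, superfluid at some intermediate temperatures, and normal again as $T\to0$.

The threshold has a simple interpretation. A dense plasma gains pressure $2z$ from its entropy, but it must suppress charge fluctuations at all wave numbers with $k^2r_c^2/2\lesssim\ln\beta$. The cost of doing so is $2z_*$. The resulting estimate (14) is the random phase approximation, used for three-dimensional Gaussian charges in Ref. [4]. The theorem shows that its change of sign locates the superfluid boundary exactly to leading order.

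At $z=(1-\delta)z_*$ the stiffness is close to one, far above the universal value $4T$ at a KT transition, while at $(1+\delta)z_*$ it is zero. Such an abrupt loss of stiffness resembles the scenario of Ref. [2], although here it occurs at large fugacity.

We have not determined the behavior inside this window, or the critical behavior at moderate fugacity. Hard disks are also outside the theorem, since Lemma 1 relies on the cosine form of the weight. The constant $T_0$ has not been estimated. For the value $r_c\approx0.94$ used in Ref. [3], the leading-order formula reaches $z_*=1$ only near $T\approx10^{-3}$, well below the temperatures reported there.
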